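\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathscr F}
\newcommand{\G}{\mathscr G}
\newcommand{\HH}{\mathscr H}
\newcommand{\ep}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}

\title[Crystallization and local equilibrium without periodicity]{Crystallization and local equilibrium for screened particles without periodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study particles on the real line that repel each other with the force $r^{-2s}$, $0<s<1$. For periodic configurations this is the gradient flow of a fractional seminorm, which De Luca, Goldman and Ponsiglione showed to converge to the equi-spaced ground state.

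We prove that neutrality alone suffices: starting from any infinite configuration of asymptotic density one, all the gaps tend to one. The convergence comes with a sharp pointwise estimate, and no bound on the initial gaps or on the energy is required.

We then add thermal noise and prove the analogue of Dyson's conjecture for the long-range Riesz gases, $\frac12<s<1$, at every temperature. Where the initial density of $N$ particles is asymptotically constant above the scale $N^\alpha$, the gaps have the equilibrium statistics at time $N^{2s\alpha}$, for any $\alpha>0$. Finally, for arbitrary initial data in the mean-field scaling, we obtain local crystallization (without noise) or local equilibrium (with noise) at every positive time and almost every point. The proofs rest on a maximum principle for the distances between pairs of particles.

\vskip .3truecm \noindent \textsc{Keywords}: Crystallization; Gradient flows; Riesz gases; Local equilibrium
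\vskip .1truecm \noindent \textsc{Mathematics Subject Classification}: 82C22, 35R11, 60K35, 74N05
\end{abstract}
\maketitle

{\small \tableofcontents}

\section*{Introduction}

The crystallization problem asks why large systems of identical particles arrange themselves periodically \cite{BL}. Its static part is to identify the ground states. Its dynamic part is to explain how order is reached from disorder. We address the second question for particles on the line that repel each other with the force $r^{-2s}$, $0<s<1$.

Our starting point is the work of De Luca, Goldman and Ponsiglione \cite{DGP}. They describe an empirical measure $\mu=\sum_i\delta_{x_i}$ through the function $u$ with $u'=\mathrm dx-\mu$, and move the particles by the gradient flow of the squared $s$-Gagliardo seminorm of $u$, renormalized if $s\ge\frac12$. Up to a constant factor in time, this flow is
\begin{equation}\label{intro1}
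\dot x_i=\sum_{k\ge1}\Big(\frac1{(x_i-x_{i-k})^{2s}}-\frac1{(x_{i+k}-x_i)^{2s}}\Big),\qquad i\in\Z .
\end{equation}
They prove that $\Lambda$-periodic solutions become equi-spaced exponentially fast, with a rate of order $\Lambda^{-2s}$. This rate vanishes as $\Lambda\to\infty$, and some periodicity is built into the data.

Our first result, Theorem \ref{thm:infinite}, removes periodicity altogether. We assume only that the initial configuration is screened, in the sense that $x_j/j\to1$, or equivalently $u(x)=o(|x|)$. It may contain arbitrarily large holes and arbitrarily tight clusters, and its energy per unit length may be infinite. We construct a solution, modulo translations, that remains screened. We then show that every such solution satisfies
\begin{equation}\label{intro2}
|x_{i+1}(t)-x_i(t)-1|\le C\sup_{j\in\Z}\frac{|x_j(0)-x_i(0)-(j-i)|}{t^{\frac1{2s}}+|j-i|}
\end{equation}
as soon as the right-hand side is small. In particular, every gap tends to one. The estimate is sharp up to the constant, which depends only on $s$. It applies to almost every realization of any stationary ergodic simple point process of unit intensity, and it gives the rate $t^{-\frac1{4s}}$ for the Poisson process.

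The estimate has a local version, which is robust enough to withstand thermal noise. Consider $N$ particles with the same repulsion, driven by independent Brownian motions at inverse temperature $\beta$. For $s=\frac12$ this is Dyson's Brownian motion, and Dyson \cite{Dy} predicted that local equilibrium is reached long before the macroscopic density has moved. Our second result, Theorem \ref{thm:dyson}, proves the corresponding statement for $\frac12<s<1$ and every $\beta>0$. This is the whole range of singular long-range Riesz potentials $r^{1-2s}$. Take the mean spacing to be of order one, so that the macroscopic time is $N^{2s}$. If the initial density near a given particle is asymptotically constant above a scale $L$, with $N^\alpha\le L\ll N$, then at time $L^{2s}$ the nearby gaps have the law of the infinite Riesz gas. The exponent $\alpha>0$ is arbitrary, so the microscopic time scale is reached up to an arbitrarily small power of $N$.

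At macroscopic times no regularity of the data is needed. Our third result, Theorem \ref{thm:meanfield}, concerns any tight sequence of initial data in the mean-field scaling. At each positive time, and near almost every point, the particles form an arithmetic progression if there is no noise and $0<s<1$. They form a Riesz gas if $\beta<\infty$ and $\frac12<s<1$.

Let us describe the method. The argument of \cite{DGP} uses the convexity of the energy and the spectral gap of its Hessian. For general data there is no finite energy and no spectral gap, and holes and clusters make the linearized equation both degenerate and singular. We work instead with the distances $x_j-x_i$, as a function of the pair $(i,j)$. Their evolution obeys a maximum principle, and \eqref{intro2} follows from two explicit barriers (Lemma \ref{lem:barrier}). The barriers take advantage of the long range of the force. A hole is squeezed by all the particles around it, and this effect absorbs the errors due to localization.

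In a time $\ell^{2s}$ the flow smooths out lengths of order $\ell$, whereas the noise displaces the particles by about $\ell^s\ll\ell$. We can therefore iterate \eqref{intro2} and control the noisy system down to any small power of $N$. A second use of the maximum principle then traps each gap between the gaps of two periodic systems, which have spacings $1\pm\eta$ and are driven by the same noise. These two gaps are ordered and their means differ by $2\eta$, so the trapped gap forgets the initial datum.

We turn to earlier work. The minimality of the equi-spaced configuration is proved in various settings in \cite{SS,Le,PS,DGP,DPPS}, and infinite equilibria are studied in \cite{GK,Fe}. The long-time behavior of finitely many hypersingular particles on a closed curve is analyzed in \cite{HSST}. For $s=\frac12$, \eqref{intro1} describes the zeros of an entire function under the backward heat flow, and local relaxation to an arithmetic progression is a key step in \cite{RT}. Related results for repeated differentiation are in \cite{FR,PeS}. That structure is special to $s=\frac12$. Mean-field limits such as \cite{BO,GLM,vM} identify the macroscopic density, but not the individual gaps.

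For the logarithmic interaction, Dyson's conjecture was established in a series of works that includes \cite{ESY,EY,ES,LY}; see \cite{KT,AL} for the relaxation of infinite determinantal dynamics. The closest statement to Theorem \ref{thm:dyson} is that of Landon and Yau \cite{LY}, who need only upper and lower bounds on the initial density. There the a priori control of the particles comes from the Stieltjes transform, which satisfies no closed equation for other interactions. At equilibrium, the infinite Riesz gas was obtained as a thermodynamic limit by Boursier \cite{Bo}. To our knowledge, neither crystallization from general non-periodic data nor relaxation to local equilibrium was known for Riesz interactions.

Several of our tools are borrowed. The monotonicity of the gaps, and its use to construct infinite systems, appear in Tsai's work on Dyson's model \cite{Ts}. The scaling argument in Lemma \ref{lem:finite}(iii) is that of B\'enilan and Crandall \cite{BC}. Coupling two systems through the same noise to compare their gaps goes back to \cite{BEYY}. Two-point maximum principles are classical for elliptic and parabolic equations \cite{IL,AC,KNV}; see \cite{JSU} for a recent degenerate nonlocal example. The new ingredients are the barriers for the particle system, the resulting pointwise estimate, and the trapping argument.

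Two questions are not addressed here. We do not prove uniqueness for the infinite system, since our estimate holds for all screened solutions. We also do not treat positive temperature for $s\le\frac12$, where particles may collide.

\section{Setting of the problem}

We fix $s\in(0,1)$ and write $a:=2s$. The letters $C,c$ denote positive constants that depend only on $s$; any further dependence is shown by a subscript. For $r,d>0$ we set
\[
f(r):=r^{-a},\qquad \phi_d(r):=f(r)-f(r+d).
\]
The function $\phi_d$ is positive, decreasing and convex, and $\phi_d(r)\le a\,d\,r^{-1-a}$.

\subsection{Configurations}
A \emph{configuration} is a strictly increasing family $X=\{x_i\}_{i\in I}$ of real numbers, where $I$ is either $\Z$ or a finite interval of $\Z$. Its signed distances and its gaps are
\[
D_{ij}:=x_j-x_i,\qquad g_i:=D_{i,i+1}.
\]
We write $D^X_{ij}$ and $g^X_i$ when several configurations are involved. We call $X$ \emph{screened} if $I=\Z$ and $x_j/j\to1$ as $|j|\to\infty$. We call it \emph{$N$-periodic with spacing $\lambda$} if $x_{i+N}=x_i+\lambda N$ for all $i\in\Z$; in this case $|D_{ij}-\lambda(j-i)|\le\lambda N$.

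Let $\lambda,L>0$ and $R\in\N\cup\{\infty\}$, and suppose that $I$ contains all $j$ with $|j-i|\le R$. The \emph{flatness} of $X$ around $i$ at scale $L$ is
\[
\F^\lambda_{i,R}(X;L):=\sup_{|j-i|\le R}\frac{|D_{ij}-\lambda(j-i)|}{L+|j-i|}.
\]
We omit $\lambda$ when $\lambda=1$, and $R$ when $R=\infty$. The flatness is non-increasing in $L$, while its product with $L$ is non-decreasing. By the triangle inequality,
\begin{equation}\label{center}
\F_{i,R'}(X;L)\le2\Big(1+\frac{|i|}L\Big)\F_{0,R}(X;L)\qquad\text{if }|i|+R'\le R .
\end{equation}
An infinite configuration is screened if and only if $\F_0(X;L)\to0$ as $L\to\infty$.

\subsection{The equations of motion}
A finite configuration evolves by
\begin{equation}\label{ode}
\dot x_i=V_i(X):=\sum_{l<i}f(D_{li})-\sum_{l>i}f(D_{il}).
\end{equation}
For periodic configurations we use the same equation, with the terms paired as in \eqref{intro1}; the resulting series converges absolutely. If the spacing is one, an integration by parts gives $V_i=-s(-\Delta)^su(x_i)$ in the normalization of \cite{DGP}. Thus \eqref{ode} is the flow studied there, up to a factor $s$ in time.

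For a general screened configuration the force may diverge when $s\le\frac12$, but differences of forces are finite. We therefore work modulo translations. Subtracting two of the equations \eqref{ode} gives, for $i<j$,
\begin{equation}\label{pair}
\dot D_{ij}=\sum_{i\le l<j}f(D_{lj})+\sum_{i<l\le j}f(D_{il})-\sum_{l>j}\phi_{D_{ij}}(D_{jl})-\sum_{l<i}\phi_{D_{ij}}(D_{li}),
\end{equation}
and in particular
\begin{equation}\label{gap}
\dot g_i=G_i:=2f(g_i)-\sum_{l>i+1}\phi_{g_i}(D_{i+1,l})-\sum_{l<i}\phi_{g_i}(D_{li}).
\end{equation}
A \emph{solution} is a family of configurations $X(t)$ whose distances are of class $C^1$ and satisfy \eqref{pair}. It is a \emph{screened solution} if $I=\Z$ and $D_{0j}(t)/j\to1$ as $|j|\to\infty$, uniformly on bounded time intervals. Periodic solutions with spacing one are screened. For every $\lambda>0$, the scaling
\begin{equation}\label{scaling}
X(t)\longmapsto\lambda X(\lambda^{-1-a}t)
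\end{equation}
maps solutions to solutions.

\section{Finite systems}

A system of ordinary differential equations on a convex open set is \emph{cooperative} if the off-diagonal derivatives of its vector field are non-negative. For such a system, a subsolution that starts below a supersolution stays below it. Both \eqref{ode}, in the positions, and \eqref{gap}, in the gaps, are cooperative, because $f$ and $\phi_d$ are decreasing.

\begin{lemma}\label{lem:finite}
Every configuration of $N\ge2$ particles generates a unique global solution $X$ of \eqref{ode}, and the following properties hold.
\begin{itemize}
\item[(i)] $g_i(t)^{1+a}\ge\min_kg_k(0)^{1+a}+N^{-a}t$.
\item[(ii)] Let $X'$ be a solution with index set $I'\subset I$. If $g_i^X\le g_i^{X'}$ at time zero whenever $i,i+1\in I'$, then the same holds at all later times.
\item[(iii)] The function $t\mapsto t^{-\frac1{1+a}}g_i(t)$ is non-increasing.
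\item[(iv)] $|x_i(t)-x_i(0)|\le C(Nt)^{\frac1{1+a}}$.
\end{itemize}
\end{lemma}

\begin{proof}
If $g_i$ is the smallest gap at some time, then at that time
\[
\dot g_i\ge2f(g_i)-2\sum_{k=1}^{N-1}\phi_{g_i}(kg_i)=2f(Ng_i).
\]
This gives (i), and hence global existence. The particles with index outside $I'$ contribute negative terms to \eqref{gap}, so (ii) follows by comparison. Applying (ii) to the solution \eqref{scaling} with $\lambda\ge1$ gives $g_i(t)\le\lambda g_i(\lambda^{-1-a}t)$, which is (iii).

For (iv) we build a traveling supersolution. Let $I=\{1,\dots,N\}$, and fix $j\in I$ and $v>0$. Let $U$ be a primitive of $-f$, and minimize
\[
\sum_{k<l}U(|p_l-p_k|)+v\sum_kp_k\qquad\text{over }p\in[0,\infty)^j .
\]
A minimizer exists because $U$ is sublinear at infinity. Its entries are distinct. This is clear if $a\ge1$. If $a<1$, moving one of two coinciding points to the right by $h$ would change the energy by at most $-ch^{1-a}+O(h)$. We order the entries increasingly. Since each of them may be moved to the right, $V_k(p)\le v$ for all $k$.

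Let $P:=p_j$. If $P>0$, we replace $p_j$ by $y\in(0,P)$ and average the minimality inequality over $y$. Since $U(P-p_k)\ge U(P)$, we get
\[
\frac{vP}2\le\frac{2N}P\int_0^P\big(U(r)-U(P)\big)\ud r=\frac{2N}{2-a}P^{1-a}.
\]
Hence $P\le C(N/v)^{1/a}$.

Now $(x_1,\dots,x_j)$ is a subsolution of the system of $j$ particles, and $\{x_j(0)+p_k+vt\}_k$ is a supersolution that starts above it. Therefore $x_j(t)-x_j(0)\le C(N/v)^{1/a}+vt$. We choose $v=t^{-1}(Nt)^{\frac1{1+a}}$. The lower bound follows by reflection.
\end{proof}

The first computation also shows that the smallest gap of a periodic solution does not decrease. Periodic solutions are therefore global as well.

\section{Flat configurations become equi-spaced}

The next theorem is the basic estimate of the paper. Its main assumption concerns the initial time only. The conditions \eqref{lateral} control the far field, and will be removed in Proposition \ref{prop:flat}.

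\begin{theorem}\label{thm:flat}
There is $\ep_0=\ep_0(s)>0$ with the following property. Let $0<\ep\le\ep_0$, $L>0$, $T:=L^a$ and $R\in\N$. Let $X$ be a solution on $[0,T]$ with $\F_{0,R}(X(0);L)\le\ep$, and assume that for all $t\in[0,T]$
\begin{equation}\label{lateral}
\max_{|j|\le R}|D_{0j}(t)-j|\le\ep R,\qquad R^{-a}+\sum_{l\in I,\ |l|>R}|D_{0l}(t)|^{-1-a}\le\frac\ep T .
\end{equation}
Then
\[
|D_{0j}(t)-j|\le C\ep\big(|j|+(T-t)^{1/a}\big)\qquad\text{for }|j|\le R,\ t\in[0,T].
\]
\end{theorem}

The proof requires a monotone form of \eqref{pair} and a pair of barriers, which we introduce first.

\subsection{The barriers}
Let $n\ge1$ and let $\{\omega_m\}_{m\ge1}$ be a strictly increasing sequence with $\omega_n>0$. We set
\[
\HH_n[\omega]:=f(\omega_n)+\sum_{1\le m<n}f(\omega_n-\omega_m)-\sum_{m>n}\phi_{\omega_n}(\omega_m-\omega_n).
\]
For fixed $\omega_n$, the term of index $m$, taken with its sign, is an increasing function of $\omega_m$. For an array $B=\{B_{ij}\}_{i<j}$ we set
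\[
\G_{ij}[B]:=\HH_{j-i}\big[\{B_{i,i+m}\}_m\big]+\HH_{j-i}\big[\{B_{j-m,j}\}_m\big].
\]
Then \eqref{pair} reads $\dot D_{ij}=\G_{ij}[D]$, where the terms with indices outside $I$ are omitted. The advantage of this form is that $B$ need not be the array of distances of any configuration.

Given $L>0$, let
\[
\theta(r):=\frac{r^s}{L^s+r^s},\qquad\chi(r):=r\,\theta(r).
\]
Since $r\theta'=s\theta(1-\theta)$, we have $\chi'=\theta+s\theta(1-\theta)$, and
\begin{equation}\label{chi}
0\le\chi'\le\min\{1,2\theta\},\qquad0\le\chi''(r)\le\frac{2\theta(r)}r,\qquad\theta(r)\le\theta(Kr)\le K^s\theta(r)\quad\text{for }K\ge1 .
\end{equation}
For integers $i<j$ and $0\le t\le T=L^a$ we write
\[
n:=j-i,\qquad r:=\big(i^2+j^2+(T-t)^{2/a}\big)^{1/2},
\]
so that $r\ge1$ and $n\le\sqrt2\,r$. Given $M\ge1$ and $0<\ep\le\frac1{6M}$, we define
\begin{equation}\label{barrier}
B^\pm_{ij}(t):=n\pm\ep h_{ij}(t),\qquad h_{ij}(t):=M\Big(1+\frac tT\Big)n-M\chi(n)+\chi(r).
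\end{equation}
These functions are $C^1$ in time because $a<2$. By \eqref{chi},
\begin{equation}\label{slopes}
\chi(r)\le h_{ij}\le2Mn+\chi(r),\qquad B^\pm_{i,j+1}-B^\pm_{ij},\ \ B^\pm_{i-1,j}-B^\pm_{ij}\in\big[\tfrac12,\tfrac32\big].
\end{equation}

\begin{lemma}\label{lem:barrier}
For every $A>0$ there are $M\ge1$ and $0<\bar\ep\le\frac1{6M}$, depending only on $s$ and $A$, such that for $0<\ep\le\bar\ep$
\[
\pm\big(\dot B^\pm_{ij}-\G_{ij}[B^\pm]\big)\ge A\ep\Big(\frac nT+\frac{\chi(r)}{r^a}\Big)\qquad\text{whenever }B_{ij}^\pm(t)>0 .
\]
\end{lemma}

\begin{proof}
Fix $i<j$, $t$ and the sign. The constants $C,c$ below do not depend on $M$ or $A$. Let $\omega_m:=B^\pm_{i,i+m}$, and for real $m>0$ let
\[
\varrho(m):=\big(i^2+(i+m)^2+(T-t)^{2/a}\big)^{1/2},\qquad\zeta(m):=\chi(\varrho(m)).
\]
Thus $\varrho(n)=r$, $|\varrho'|\le1$ and $0\le\varrho''\le1/\varrho$.

\smallskip\noindent\emph{Step 1: pairing the terms.}
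For $k\ge1$ set $q_k:=\omega_{n+k}-\omega_n$. Set $p_k:=\omega_n-\omega_{n-k}$ if $k<n$, and $p_k:=\omega_k$ if $k\ge n$. Since $f(\omega_m)\to0$ as $m\to\infty$,
\[
\HH_n[\omega]=\sum_{k\ge1}\big(f(p_k)-f(q_k)\big)=-\sum_{k\ge1}c_k(p_k-q_k),
\]
where $c_k$ is the mean value of $|f'|$ between $p_k$ and $q_k$. For a function $\psi$ let
\[
\Delta_k\psi:=\begin{cases}2\psi(n)-\psi(n-k)-\psi(n+k)&\text{if }k<n,\\ \psi(n)+\psi(k)-\psi(n+k)&\text{if }k\ge n.\end{cases}
\]
This expression vanishes for linear $\psi$. Hence $p_k-q_k=\pm\ep e_k$, where
\[
e_k:=Mb_k+d_k,\qquad b_k:=-\Delta_k\chi,\qquad d_k:=\Delta_k\zeta .
\]
We have $b_k\ge0$, because $\chi$ is convex and $\chi(0)=0$.

By \eqref{slopes}, $q_k\in[\frac k2,\frac{3k}2]$ and $0<p_k\le\frac{3k}2+\ep r$. Moreover $p_k\ge\frac k2$, except possibly for the lower barrier and $k\ge n$. In that case, $e_k<0$ implies $p_k>q_k$. Therefore
\begin{equation}\label{ck}
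c_k\ge c\,(k+\ep r)^{-1-a}\quad\text{for all }k,\qquad c_k\le Ck^{-1-a}\quad\text{if }e_k<0 .
\end{equation}

\smallskip\noindent\emph{Step 2: the localization terms.}
We claim that
\begin{align}
d_k&\ge\tfrac12\chi(r)&&\text{if }n\le r/8\text{ and }n\le k\le r,\label{dgood}\\
d_k&\ge-C\chi(r)\min\{(k/r)^2,(k/r)^s\}&&\text{for all }k\ge1.\label{dbad}
\end{align}
Let $k\ge n$. On $[k,n+k]$ we have $\varrho\le r+k$, so $|\zeta'|\le2\theta(r)(1+k/r)^s$ by \eqref{chi}. Thus
\[
d_k\ge\chi(r)\Big(1-\frac{2n}r\Big(1+\frac kr\Big)^s\Big).
\]
This proves \eqref{dgood}. In the remaining cases with $k\ge n$ we have $k>r/8$, and the same inequality gives \eqref{dbad}.

Let now $k<n$. If $k\le r/2$, then $r/2\le\varrho\le3r/2$ on $[n-k,n+k]$. There $|\zeta''|\le C\theta(r)/r$, so $|d_k|\le C\chi(r)(k/r)^2$. If $r/2<k<n$, then $d_k\ge-2\chi(r+k)\ge-C\chi(r)$. This completes the proof of \eqref{dbad}.

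Let $\Sigma:=\sum_kc_k\max\{e_k,0\}$. Since $s<a<2$, \eqref{ck} and \eqref{dbad} yield
\[
\mp\ep^{-1}\HH_n[\omega]=\sum_kc_ke_k\ge\Sigma-C\chi(r)r^{-a}.
\]
By the symmetry $B^\pm_{ij}=B^\pm_{-j,-i}$, the second half of $\G_{ij}$ satisfies the same bound with $0$ in place of $\Sigma$. Finally, $|\dot r|\le\frac1ar^{1-a}$, so that $\dot h_{ij}\ge Mn/T-C\chi(r)r^{-a}$. Altogether, for some $C_1=C_1(s)$,
\[
\pm\ep^{-1}\big(\dot B^\pm_{ij}-\G_{ij}[B^\pm]\big)\ge\frac{Mn}T+\Sigma-C_1\frac{\chi(r)}{r^a}.
\]
We take $M\ge2A$. It remains to arrange that
\begin{equation}\label{goal}
\frac{Mn}{2T}+\Sigma\ge(A+C_1)\frac{\chi(r)}{r^a}.
\end{equation}

\smallskip\noindent\emph{Step 3: choice of the parameters.}
Let $0<\delta\le\frac18$ and assume $\ep\le\delta$. There are three cases.

Suppose that $n\le\delta r$. Then $\delta r\ge1$, so $[\delta r,3\delta r]$ contains at least $\delta r$ integers $k$, and \eqref{dgood} applies to all of them. By \eqref{ck}, $\Sigma\ge c(\delta r)^{-a}\chi(r)$. We fix $\delta=\delta(s,A)$ so small that this implies \eqref{goal}.

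Suppose that $n>\delta r$ and $n\ge L$. Then $\chi(r)r^{-a}\le r^{1-a}\le C_\delta n^{1-a}\le C_\delta n/T$, and \eqref{goal} holds for large $M$.

Suppose that $n>\delta r$ and $n<L$. For $n\le k\le2n$, the convexity of $\chi$ gives
\[
b_k\ge\chi(2n)-2\chi(n)=2\chi(n)\Big(\frac{\theta(2n)}{\theta(n)}-1\Big)\ge2\,\frac{2^s-1}{2^s+1}\,\chi(n)\ge c\,\delta^{1+s}\chi(r).
\]
For these $k$ we also have $d_k\ge-C\chi(r)$, and $c_k\ge cn^{-1-a}$ because $\ep r<n$. Hence, for large $M$,
\[
\Sigma\ge c\,M\delta^{1+s}\chi(r)n^{-a}\ge c\,M\delta^{1+s}\chi(r)r^{-a},
\]
and \eqref{goal} holds again.

We fix $M=M(s,A)$ accordingly and set $\bar\ep:=\min\{\delta,\frac1{6M}\}$.
\end{proof}

\subsection{The comparison argument}
\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $A=A(s)$ be a large constant, to be fixed below, and let $M,\bar\ep$ be given by Lemma \ref{lem:barrier}. Set $\ep_0:=\bar\ep/9$, and let $B^\pm$ be the barriers \eqref{barrier} with $9\ep$ in place of $\ep$. The second condition in \eqref{lateral} gives $R\ge2L$. We claim that
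\begin{equation}\label{trap}
B^-_{ij}(t)<D_{ij}(t)<B^+_{ij}(t)\qquad\text{for }-R\le i<j\le R,\ t\in[0,T].
\end{equation}
By \eqref{slopes}, the theorem follows from \eqref{trap} by taking one of the two indices equal to zero.

Suppose first that $t=0$ or $\max\{|i|,|j|\}\ge R/2$. Then $r\ge L$, so $\chi(r)\ge r/2$. If $t=0$ we have $|D_{ij}-n|\le\ep(2L+|i|+|j|)$, and in the other case $|D_{ij}-n|\le2\ep R$. Both bounds are at most $4\ep r<9\ep\chi(r)$, so \eqref{trap} holds.

If the claim is false, there is thus a first time $t>0$ at which one of the inequalities becomes an equality, and this happens for a pair with $|i|,|j|<R/2$. For this pair, $r\le R$. Each term of $\G_{ij}$ involves one further index $l$, as in \eqref{pair}. We call the term \emph{remote} if $|l|>R$. Remote terms are negative.

Assume that $D_{ij}=B_{ij}^+$. Then $\dot B^+_{ij}\le\dot D_{ij}=\G_{ij}[D]$. By monotonicity, each non-remote term of $\G_{ij}[D]$ is at most the corresponding term of $\G_{ij}[B^+]$. We discard the remote terms of $\G_{ij}[D]$ and estimate those of $\G_{ij}[B^+]$ by \eqref{slopes}. This gives
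\[
\dot B^+_{ij}-\G_{ij}[B^+]\le CB^+_{ij}R^{-a}\le C\big(n+\ep\chi(r)\big)R^{-a}\le C\ep\Big(\frac nT+\frac{\chi(r)}{r^a}\Big).
\]

Assume instead that $D_{ij}=B^-_{ij}$, so that $0<B^-_{ij}\le n$. The same argument, with the inequalities reversed, leaves the remote terms of $\G_{ij}[D]$. By \eqref{lateral}, $|D_{0i}|$ and $|D_{0j}|$ are at most $\frac23|D_{0l}|$ for $|l|>R$. Hence
\[
\G_{ij}[B^-]-\dot B^-_{ij}\le Cn\sum_{|l|>R}|D_{0l}|^{-1-a}\le C\ep\,\frac nT .
\]

In both cases $C$ does not depend on $M$ or $A$. For $A$ large, we contradict Lemma \ref{lem:barrier}.
\end{proof}

\begin{proposition}\label{prop:flat}
There is $\ep_1=\ep_1(s)>0$ such that the following holds for $0<\ep\le\ep_1$ and $L>0$. Let $X$ be either a screened solution, with $R=\infty$, or a solution with $N$ particles, with $NL^a\le(\ep R)^{1+a}$. If $\F_{i,R}(X(0);L)\le\ep$, then
\[
|D_{ij}(t)-(j-i)|\le C\ep\big(|j-i|+(L^a-t)^{1/a}\big)\qquad\text{for }|j-i|\le R,\ 0\le t\le L^a .
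\]
\end{proposition}

\begin{proof}
We may assume that $i=0$. A screened solution satisfies \eqref{lateral} for all large finite $R$, so Theorem \ref{thm:flat} applies.

In the finite case $N>R$, whence $L\le R$. By Lemma \ref{lem:finite}(iv),
\[
|D_{0j}(t)-j|\le2\ep R+C(NL^a)^{\frac1{1+a}}\le C\ep R\qquad\text{for }|j|\le R .
\]
In particular $|D_{0l}(t)|\ge R/2$ for $|l|>R$. The left-hand side of the second condition in \eqref{lateral} is then at most $CNR^{-1-a}\le C\ep L^{-a}$. We apply Theorem \ref{thm:flat} with $C\ep$ in place of $\ep$.
\end{proof}

\section{Dynamics of infinitely many particles}

We can now prove that every screened configuration crystallizes.

\begin{theorem}\label{thm:infinite}
Let $0<s<1$ and let $X^0$ be a screened configuration. There exists a screened solution on $[0,\infty)$ starting from $X^0$. Every such solution satisfies
\begin{equation}\label{rate}
|g_i(t)-1|\le C\,\F_i\big(X^0;t^{\frac1{2s}}\big)\qquad\text{whenever }\F_i\big(X^0;t^{\frac1{2s}}\big)\le\ep_1 .
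\end{equation}
In particular, for every $K>0$,
\begin{equation}\label{crystal}
\lim_{t\to\infty}\ \max_{|i|\le Kt^{1/(2s)}}|g_i(t)-1|=0 .
\end{equation}
\end{theorem}

\begin{proof}
The estimate \eqref{rate} is Proposition \ref{prop:flat} with $L^a=t$ and $j=i+1$. Since $\F_0(X^0;L)\to0$ as $L\to\infty$, \eqref{crystal} follows from \eqref{rate} and \eqref{center}.

To prove existence, let $X^R$ be the finite solution starting from $\{x^0_j\}_{|j|\le R}$. By Lemma \ref{lem:finite}(ii), its gaps $g_i^R(t)$ decrease to some limits $g_i(t)\ge0$ as $R\to\infty$.

Given $0<\ep\le\ep_1$, every large $L$ satisfies $\F_0(X^0;L)\le\ep$. For such an $L$ and all large $R$, Proposition \ref{prop:flat} gives
\begin{equation}\label{approx1}
|D^R_{0j}(t)-j|\le C\ep(L+|j|)\qquad\text{for }|j|\le R,\ t\le L^a .
\end{equation}
Next, fix $i$. For every large $T$, the same proposition gives $g^R_i(T)\ge\frac12$ for all large $R$. By Lemma \ref{lem:finite}(iii),
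\begin{equation}\label{approx2}
g_i^R(t)\ge g_i(t)\ge\tfrac12(t/T)^{\frac1{1+a}}\qquad\text{for }t\le T .
\end{equation}

Fix $i<j$ and a bounded time interval, and consider \eqref{pair} for $X^R$. By \eqref{approx1} with a small $\ep$, the terms with large $|l|$ are $O(|l|^{-1-a})$, uniformly in $R$ and $t$. By \eqref{approx2}, the finitely many other terms are $O(t^{-\frac a{1+a}})$, uniformly in $R$. By dominated convergence, the limit distances satisfy the integrated form of \eqref{pair}.

The gaps $g_i$ are therefore continuous and positive on $[0,\infty)$. So the right-hand side of \eqref{pair} is continuous, and the distances are $C^1$. The solution is screened by \eqref{approx1}, since $\ep$ is arbitrary.
\end{proof}

\begin{remark}
If $\sup_j|x^0_j-j|\le H$, then \eqref{rate} gives $\sup_i|g_i(t)-1|\le CHt^{-\frac1{2s}}$ for $t\ge CH^{2s}$.

By the ergodic theorem, a stationary ergodic simple point process of unit intensity is almost surely screened, so \eqref{crystal} holds almost surely. Suppose that the initial gaps are independent and identically distributed, with mean one and finite variance, as for the Poisson process seen from one of its points. Kolmogorov's inequality on the ranges $|j|\le2^mL$, $m\ge0$, shows that $L^{1/2}\F_0(X^0;L)$ is bounded in probability. Hence so is $t^{\frac1{4s}}(g_0(t)-1)$ as $t\to\infty$.
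\end{remark}

\begin{remark}
The estimate \eqref{rate} is sharp at every large time $t$. Let $\Lambda:=\lceil t^{1/a}\rceil\ge4$ and $x_j^0:=j+h\sin(2\pi j/\Lambda)$, so that $\F_0(X^0;t^{1/a})\le2h/\Lambda$. Linearizing the periodic system at $\Z$ gives, as $h\to0^+$,
\[
g_0(t)-1=he^{-\mu t}\sin\frac{2\pi}\Lambda+o(h),\qquad\mu:=2a\sum_{k\ge1}\frac{1-\cos(2\pi k/\Lambda)}{k^{1+a}}\le C\Lambda^{-a}.
\]
Thus $g_0(t)-1\ge c\,\F_0(X^0;t^{1/a})$ for small $h$.
\end{remark}

\section{Relaxation to local equilibrium}

In this section we consider the Langevin dynamics
\begin{equation}\label{sde}
\mathrm dx_i=V_i(X)\ud t+\sqrt{2/\beta}\ud W_i .
\end{equation}
We assume throughout that
\[
\text{either}\quad\beta=\infty\ \text{ and }\ 0<s<1,\qquad\text{or}\quad0<\beta<\infty\ \text{ and }\ \tfrac12<s<1 .
\]
The system either has $N$ particles, driven by $N$ independent standard Brownian motions, or is $N$-periodic, in which case these Brownian motions are extended by $W_{i+N}=W_i$. Lemma \ref{lem:repulsion} below shows that there are no collisions, so \eqref{sde} has a unique global strong solution. The scaling \eqref{scaling} changes $\beta$ into $\lambda^{a-1}\beta$.

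For $\beta<\infty$, let $\pi^N_{\beta,\lambda}$ be the law of the $N$-periodic sequence of gaps whose density on the simplex $\{g_i>0,\ g_1+\dots+g_N=\lambda N\}$ is proportional to $e^{-\beta E}$, where
\[
E:=\frac1{a-1}\sum_{i=1}^N\sum_{k\ge1}\big(D_{i,i+k}^{1-a}-(\lambda k)^{1-a}\big).
\]
Since $V=-\nabla E$ and the boundary of the simplex is never reached, $\pi^N_{\beta,\lambda}$ is invariant for the gaps of the periodic dynamics. Up to a dilation and the normalization of $\beta$, it is the circular Riesz gas of exponent $2s-1\in(0,1)$.

By \cite[Theorems 3 and 4]{Bo}, the finite-dimensional marginals of $\pi^N_{\beta,\lambda}$ converge as $N\to\infty$. The limit $\pi_{\beta,\lambda}$ is the law of the gaps of the infinite Riesz gas under its Palm measure. We use this result only to name the limit, since our proof compares the dynamics directly with $\pi^N_{\beta,\lambda}$. For $\beta=\infty$, we let $\pi_{\infty,\lambda}$ be the Dirac mass at the constant sequence $\lambda$.

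\begin{theorem}\label{thm:dyson}
Let $\lambda,\alpha>0$. For $N\to\infty$, let $X=X^N$ be solutions of \eqref{sde} with $N$ particles and deterministic initial data. Let $L=L_N\ge1$ and $R=R_N\in\N$ satisfy
\begin{equation}\label{hyp}
\F^\lambda_{0,R}(X(0);L)\to0,\qquad\frac{NL^{2s}}{R^{1+2s}}\to0 .
\end{equation}
If $\beta<\infty$, assume also that $L\ge N^\alpha$. Then the gaps $\{g_i(T)\}_i$ at time $T:=L^{2s}$ converge to $\pi_{\beta,\lambda}$ in the sense of finite-dimensional distributions.
\end{theorem}

For any $L=o(N)$, the second condition in \eqref{hyp} can be met with $R=o(N)$. The hypothesis then involves only a vanishing fraction of the particles.

By \eqref{scaling}, which multiplies $L$ and $\beta$ by constants, it is enough to prove the theorem for $\lambda=1$. Since $R<N$, \eqref{hyp} implies that $L/R\to0$. If $\beta=\infty$, Proposition \ref{prop:flat} gives $D_{0j}(T)\to j$ for every $j$, and the proof is complete.

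\subsection{Positive temperature and $\frac12<s<1$}
Here $\beta<\infty$ and $1<a<2$. We need four auxiliary results. The first one bounds the gaps from below. For periodic systems, sums over $i$ run over one period.

\begin{lemma}\label{lem:repulsion}
Let $X$ be a finite or periodic solution of \eqref{sde} with deterministic initial datum, defined up to the first collision. Let $\ell\in\N$, and let $\tau$ be the first time at which $D_{i,i+k}<k/4$ for some $i$ and some $k>\ell$. Set $\nu:=\frac{3a}{a-1}$ and, for $p\ge1$, $S:=\sum_ig_i^{-p}$. Then, for all $T,K>0$,
\[
\PP\Big(\sup_{t\le\min\{T,\tau\}}S(t)\ge K\Big)\le\frac{S(0)+C_{p,\beta}\,TN\ell^{\nu p}}K .
\]
\end{lemma}

If $\ell=N$, then $\tau$ is never reached by a finite system, nor by a periodic system with spacing one. Letting $K\to\infty$, and using \eqref{scaling} for the other spacings, we see that collisions do not occur.

\begin{proof}
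We first show that, for every $k\ge1$,
\begin{equation}\label{holder}
\sum_ig_i^{-p-1}\phi_{g_i}(g_{i+1}+\dots+g_{i+k})\le\phi_1(k)\sum_ig_i^{-p-1-a}.
\end{equation}
Let $\psi(v):=1-(1+v)^{-a}$, so that $\phi_d(k)=k^{-a}\psi(d/k)$. The quotient
\[
\frac{v\psi'(v)}{\psi(v)}=\frac{av}{(1+v)^{1+a}-(1+v)}
\]
is decreasing and lies in $(0,1)$, since the denominator is strictly convex and vanishes at $0$ with slope $a$. So $\log\psi$ is a concave function of $\log v$, and there is $\vartheta=\vartheta_k\in(0,1)$ with $\phi_d(k)\le\phi_1(k)d^\vartheta$ for all $d>0$. By Jensen's inequality and homogeneity,
\[
\phi_{g_i}(g_{i+1}+\dots+g_{i+k})\le\frac1k\sum_{m=1}^k\phi_{g_i}(kg_{i+m})\le\frac{\phi_1(k)}k\sum_{m=1}^kg_i^\vartheta\,g_{i+m}^{-a-\vartheta}.
\]
H\"older's inequality now gives \eqref{holder}. The same bound holds for the gaps to the left of $g_i$.

In each of the two sums in \eqref{gap}, we use \eqref{holder} for the $\ell$ nearest particles, and we note that $\sum_{k\le\ell}\phi_1(k)=1-(\ell+1)^{-a}$. Before time $\tau$, the other particles contribute at most $Cg_i$. By It\^o's formula, the drift of $S$ is at most
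\[
\sum_i\Big(-2p(\ell+1)^{-a}g_i^{-p-1-a}+C_{p,\beta}\big(g_i^{-p}+g_i^{-p-2}\big)\Big).
\]
Since $a>1$, a summand is negative if $g_i\le c_{p,\beta}\,\ell^{-\frac a{a-1}}$. Otherwise it is at most $C_{p,\beta}\,\ell^{\nu p}$. We conclude by stopping the process when $S$ reaches $K$ and taking expectations.
\end{proof}

The next lemma compares the noisy flow with the deterministic one.

\begin{lemma}\label{lem:noise}
Let $X$ be a finite or periodic solution of \eqref{sde}, and let $Y$ be the solution of \eqref{ode} with the same initial datum. Then, for all $T,h>0$,
\[
\PP\Big(\sup_{t\le T}\max_i|x_i(t)-y_i(t)|\ge h\Big)\le2Ne^{-\frac{\beta h^2}{4T}} .
\]
\end{lemma}

\begin{proof}
Let $w:=X-Y$. Then $V_i(X)-V_i(Y)=\sum_{l\ne i}c_{il}(w_l-w_i)$, where
\begin{equation}\label{cil}
c_{il}=c_{li}:=a\int_0^1\big|\xi D^X_{il}+(1-\xi)D^Y_{il}\big|^{-1-a}\ud\xi>0 .
\end{equation}
By symmetry, $\sum_i\sinh(\mu w_i)(V_i(X)-V_i(Y))\le0$ for every $\mu>0$. It\^o's formula shows that $e^{-\mu^2t/\beta}\sum_i\cosh(\mu w_i)$ is a positive supermartingale. The probability in the statement is thus at most $2Ne^{\mu^2T/\beta-\mu h}$. We take $\mu=\frac{\beta h}{2T}$.
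\end{proof}

Combining Lemma \ref{lem:noise} with Proposition \ref{prop:flat} brings the flatness down to almost microscopic scales.

\begin{proposition}\label{prop:local}
Let $0<\kappa<\min\{\alpha,1\}$ and $\eta>0$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $X,L,R$ are as in Theorem \ref{thm:dyson} with $\lambda=1$, and $R':=\lfloor R/2\rfloor$;
\item[(b)] $X$ is an $N$-periodic solution of \eqref{sde} with spacing one, whose initial datum is independent of the noise, and $L:=N^2$, $R':=\infty$.
\end{itemize}
Let $T:=L^a$. With probability tending to one,
\[
\F_{i,R'}(X(t);N^\kappa)\le\eta\qquad\text{for all }|i|\le L\text{ and }t\in[T/2,T].
\]
In case (b), if $X(0)=\Z$, the same holds for all $t\in[0,T]$.
\end{proposition}

\begin{proof}
In case (b) the initial flatness at scale $L$ is at most $1/N$. In both cases, by \eqref{center} and \eqref{hyp}, there is a deterministic sequence $\eta_0=\eta_0(N)\to0$ such that
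\[
\F_{i,R'}(X(0);4^{-1/a}L)\le\eta_0\quad\text{for }|i|\le L,\qquad NT\le(\eta_0R')^{1+a}.
\]

Fix $\gamma\in(s,1)$, and set $\ell_0:=L$ and $\ell_{m+1}:=\max\{\ell_m^\gamma,N^\kappa\}$. Since $L\le N^2$, we have $\ell_{\bar m}=N^\kappa$ for some $\bar m\ge1$ independent of $N$. Set $t_1:=T/4$ and $t_{m+1}:=t_m+\ell_m^a$ for $m\ge1$. Since $\ell_1=o(L)$, we have $t_{\bar m}\le T/2$ for large $N$.

The \emph{restart times} of level $m\ge1$ are the times $t_m+k\ell_m^a\le T$, with $k=0,1,\dots$. The only restart time of level $0$ is $0$. For a restart time $t'$, let $Y^{t'}$ be the solution of \eqref{ode} that equals $X(t')$ at time $t'$. Let $\Omega$ be the event that
\[
\max_i|x_i(t)-y^{t'}_i(t)|\le2\ell_m^s\log N\qquad\text{for }t\in[t',t'+2\ell_m^a],
\]
for every $m<\bar m$ and every restart time $t'$ of level $m$. There are $O(N^4)$ such conditions. By Lemma \ref{lem:noise} and the Markov property, each one fails with probability at most $2Ne^{-\frac\beta2(\log N)^2}$. Hence $\PP(\Omega)\to1$.

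We prove by induction that, for $1\le m\le\bar m$, there are deterministic sequences $\eta_m\ge\eta_0$ tending to zero such that, on $\Omega$,
\[
\F_{i,R'}(X(t);\ell_m)\le\eta_m\qquad\text{for }|i|\le L,\ t\in[t_m,T].
\]
Let $0\le m<\bar m$ and $t\in[t_{m+1},T]$. If $m=0$, take $t':=0$. Otherwise take a restart time $t'$ of level $m$ with $\ell_m^a\le t-t'\le2\ell_m^a$. In both cases $\F_{i,R'}(X(t');(t-t')^{1/a})\le\eta_m$. By Proposition \ref{prop:flat},
\[
|y_j^{t'}(t)-y^{t'}_i(t)-(j-i)|\le C\eta_m|j-i|\qquad\text{for }|j-i|\le R' .
\]
So we may take $\eta_{m+1}:=(1+C)\eta_m+4\ell_m^{s-\gamma}\log N$. The case $m=\bar m$ is the first assertion.

If $X(0)=\Z$, we repeat the argument with $t_m:=0$ for all $m$. For $t\le\ell_m^a$ we use the restart time $0$, for which $Y^0\equiv\Z$.
\end{proof}

The last lemma is a pathwise statement. It says that two systems with the same noise, whose distances are ordered above a scale $\ell$, have almost ordered gaps.

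\begin{lemma}\label{lem:order}
Let $\ell\in\N$, $0<\sigma\le1$, $L\ge16\ell/\sigma$ and $T:=L^a$. Let $X$ and $Y$ be solutions of \eqref{sde}, each finite or periodic, driven by the same $W_i$ for $|i|\le L$. Assume that for all $t\in[T/2,T]$ and all $-L\le i<j\le L$:
\begin{itemize}
\item[(i)] $D^X_{ij}-D^Y_{ij}\le\ell$, and $D^X_{ij}\le D^Y_{ij}$ if $j-i\ge\ell$;
\item[(ii)] $D^X_{ij}$ and $D^Y_{ij}$ are at most $2(\ell+j-i)$;
\item[(iii)] $\sum_{|l|>L}|D^Y_{kl}|^{-1-a}\le1/L$ for $|k|\le L/2$;
\item[(iv)] in at least one of the two systems, all the gaps are at least $\sigma$.
\end{itemize}
Then, for $|k|+1\le L$,
\[
g^X_k(T)\le g^Y_k(T)+\frac CL\Big(\frac\ell\sigma\Big)^{1+a}+\frac{8\ell(|k|+1)^2}{L^2}.
\]
\end{lemma}

\begin{proof}
For $|l|\le L$ the function $w_l:=x_l-y_l$ is $C^1$ in time. Set $\psi_l:=4\ell\,l^2/L^2$, and let $\mathfrak m$ be the maximum of
\[
w_j(t)-w_i(t)-\psi_i-\psi_j-2\ell\,\frac{T-t}T\qquad\text{over }-L\le i\le j\le L,\ t\in[T/2,T].
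\]
It suffices to show that $\mathfrak m\le CL^{-1}(\ell/\sigma)^{1+a}$. Assume that $\mathfrak m>0$, and let $(i,j,t)$ be a maximum point. By (i), we have $t>T/2$, $|i|,|j|<L/2$ and $0<j-i<\ell$. Set $\Delta:=w_j-w_i$. At time $t$ we have $\Delta\ge\mathfrak m$ and $\dot\Delta\ge-2\ell/T\ge-2\ell/L$.

Define $c_{kl}$ by \eqref{cil}, with $c_{ll}:=0$. In the equation for $\Delta$, the particles of $X$ with $|l|>L$ give a negative contribution. Those of $Y$ contribute at most $C\ell/L$, by (ii) and (iii). Hence
\begin{equation}\label{sumJ}
-\frac{C\ell}L\le\sum_{|l|\le L}J_l,\qquad J_l:=c_{jl}(w_l-w_j)+c_{il}(w_i-w_l).
\end{equation}

For $i\le l\le L$, maximality gives
\[
w_l-w_j\le\psi_l-\psi_j\le\frac{8\ell}L|l-j|\le\frac\sigma2|l-j| .
\]
If $w_l-w_j>0$, then by (iv) both $|D^X_{jl}|$ and $|D^Y_{jl}|$ are at least $\frac\sigma2|l-j|$. Therefore
\begin{equation}\label{plus}
c_{jl}(w_l-w_j)_+\le\frac{C\ell}{\sigma^{1+a}L}\,|l-j|^{-a}\qquad\text{for }i\le l\le L,\ l\neq j .
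\end{equation}
In the same way, $c_{il}(w_i-w_l)_+$ satisfies this bound with $|l-i|$ in place of $|l-j|$, for $-L\le l\le j$ and $l\ne i$. These two bounds control $J_l$ for $i\le l\le j$.

For $l>j$ we have $c_{il}\le c_{jl}$, so that
\[
J_l=(c_{jl}-c_{il})(w_l-w_j)-c_{il}\Delta\le c_{jl}(w_l-w_j)_+-c_{il}\Delta .
\]
Symmetrically, $J_l\le c_{il}(w_i-w_l)_+$ for $l<i$. Since $a>1$, the bounds \eqref{plus} are summable, and \eqref{sumJ} gives
\[
\mathfrak m\sum_{l=j+1}^{j+\ell}c_{il}\le\frac{C\ell}{\sigma^{1+a}L}.
\]
By (ii), the sum on the left is at least $c\,\ell^{-a}$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyson} for $\beta<\infty$]
Recall that $\lambda=1$ and that $N^\alpha\le L\le N$ for large $N$. Fix $\kappa>0$ with $(\nu+2)(1+a)\kappa<\alpha$, and set $\ell:=\lceil N^\kappa\rceil$ and $\sigma:=\ell^{-\nu-1}$. Then
\begin{equation}\label{small}
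L^{-1}(\ell/\sigma)^{1+a}\to0 .
\end{equation}

Fix $0<\eta<\frac14$. We extend the $N$ Brownian motions that drive $X$ periodically, and use them to drive three $N$-periodic solutions. The solutions $Z^\pm$ start from $(1\pm\eta)\Z$. The solution $Z^0$ has initial gaps distributed according to $\pi^N_{\beta,1}$, independently of the noise, so its gaps are stationary in time.

We claim that, with probability tending to one, each of the four systems satisfies
\begin{equation}\label{fourlaws}
|D_{ij}(t)-\lambda'(j-i)|\le\frac\eta8\big(\ell+|j-i|\big)\qquad\text{for }t\in[T/2,T],
\end{equation}
where $\lambda'=1$ for $X$ and $Z^0$, and $\lambda'=1\pm\eta$ for $Z^\pm$. For $X$ the range of indices is $|i|\le L$, $|j-i|\le R'$. For the periodic systems $i$ and $j$ are arbitrary.

For $X$, the claim is Proposition \ref{prop:local}(a). For $Z^0$, case (b) gives the bound on a time interval of length $N^{2a}/2\ge T$, and stationarity transfers it to $[T/2,T]$. For $Z^\pm$, we use \eqref{scaling} and the last assertion of that proposition, and we obtain the bound on all of $[0,T]$.

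In particular, with probability tending to one, the time $\tau$ of Lemma \ref{lem:repulsion} is at least $T$ for both $Z^+$ and $Z^-$. We apply that lemma with $K=\sigma^{-p}$. The resulting bound is $C_{p,\beta}TN\ell^{-p}$, which tends to zero if $p$ is large. Hence, with probability tending to one, all the gaps of $Z^\pm$ are at least $\sigma$ on $[0,T]$.

On the intersection of these events, Lemma \ref{lem:order} applies to the four ordered pairs
\[
(Z^-,X),\qquad(X,Z^+),\qquad(Z^-,Z^0),\qquad(Z^0,Z^+).
\]
Indeed, by \eqref{fourlaws} the difference of the distances in each pair is at most $-\eta(j-i)+\frac\eta4(\ell+j-i)$, which gives (i). Conditions (ii) and (iv) are clear. For $|k|\le L/2$ and $|l|>L$, \eqref{fourlaws} gives $|D_{kl}|\ge\frac12|l-k|$ for the periodic systems, and $|D_{kl}|\ge\frac12\min\{|l-k|,R'\}$ for $X$. The sum in (iii) is therefore at most $CL^{-a}+CNR^{-1-a}$. By \eqref{hyp} and $a>1$, this is less than $1/L$ for large $N$.

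Fix $k\in\Z$. By Lemma \ref{lem:order} and \eqref{small}, with probability tending to one,
\[
g_k^X(T),\ g_k^{Z^0}(T)\in\big[g_k^{Z^-}(T)-o(1),\ g_k^{Z^+}(T)+o(1)\big],
\]
where the errors $o(1)$ are deterministic.

The noise cancels in the differences $g^{Z^+}_i-g^{Z^-}_i$, and \eqref{gap} is cooperative as a system for the $N$ gaps in a period. Hence $g_k^{Z^-}(T)\le g_k^{Z^+}(T)$ almost surely. Moreover, the law of the gaps of $Z^\pm$ is invariant under shifts of the index, and their sum over a period is $(1\pm\eta)N$. So $\EE\,g_k^{Z^\pm}(T)=1\pm\eta$. It follows that
\[
\limsup_{N\to\infty}\ \EE\min\big\{1,|g_k^X(T)-g_k^{Z^0}(T)|\big\}\le2\eta .
\]
Neither $X$ nor $Z^0$ depends on $\eta$, so $g_k^X(T)-g_k^{Z^0}(T)\to0$ in probability for every $k$. Since the gaps of $Z^0(T)$ have law $\pi^N_{\beta,1}$, the theorem follows.
\end{proof}

\subsection{Arbitrary initial data}
We return to both ranges of $(\beta,s)$. Let $X^N=\{x_1,\dots,x_N\}$ solve \eqref{sde} with deterministic initial data. Our only assumption is that the measures $\frac1N\sum_i\delta_{x_i(0)/N}$ form a tight sequence. They may, for instance, concentrate at a point.

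Let $Y^N$ be the solution of \eqref{ode} with the same data, and set
\[
Q^N(m,t):=\frac1N\,y_{\lceil mN\rceil}(N^at),\qquad m\in(0,1),\ t\ge0 .
\]
These functions are non-decreasing in $m$. By Lemma \ref{lem:finite}(iv), they are uniformly H\"older continuous in $t$. By Helly's theorem, any subsequence has a further subsequence along which $Q^N$ converges pointwise to some function $Q$. We work along such a subsequence.

Since $a<2$, Lemma \ref{lem:noise} shows that for every $t$
\begin{equation}\label{macro}
N^{-1}\max_i|x_i(N^at)-y_i(N^at)|\to0\qquad\text{in probability}.
\end{equation}
So $Q(\cdot,t)$ is a quantile function of the macroscopic distribution at time $t$, whatever the value of $\beta$. We shall not need the equation satisfied by this distribution, for which we refer to \cite{BO,GLM}.

We say that $(m,t)$ is \emph{regular} if the quotient
\[
q_h(m,t'):=\frac{Q(m+h,t')-Q(m,t')}h
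\]
has a limit $\lambda(m,t)\in(0,\infty)$ as $h\to0$ and $t'\to t^-$ jointly. For example, $(m,t)$ is regular if the macroscopic distribution has a density that is positive and continuous near $(Q(m,t),t)$. In that case $\lambda(m,t)$ is the inverse of the density.

\begin{theorem}\label{thm:meanfield}
For every $t>0$, the point $(m,t)$ is regular for almost every $m\in(0,1)$. If $(m,t)$ is regular and $i_N/N\to m$, then the gaps $\{g_{i_N+k}(N^{2s}t)\}_k$ of $X^N$ converge to $\pi_{\beta,\lambda(m,t)}$ in the sense of finite-dimensional distributions.
\end{theorem}

\begin{proof}
Let $b:=\frac1{1+a}$. By Lemma \ref{lem:finite}(i) and (iii), we have $q_h(m,t')\ge(t')^b$, and $(t')^{-b}q_h(m,t')$ is non-increasing in $t'$. Take positive times $t_k\uparrow t$, and set
\[
u_k:=t_k^{-b}Q(\cdot,t_k)-t^{-b}Q(\cdot,t).
\]
Each $u_k$ is non-decreasing, and $u_k\to0$ pointwise. For almost every $m$, all the functions $Q(\cdot,t_k)$ and $Q(\cdot,t)$ are differentiable at $m$, and $u_k'(m)$ is non-negative and non-increasing in $k$. Since $\int_{m_1}^{m_2}u_k'\le u_k(m_2)-u_k(m_1)\to0$, we have $u_k'(m)\to0$ for almost every $m$.

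At such a point let $\lambda:=\partial_mQ(m,t)\ge t^b$. For $t'\in[t_k,t]$,
\[
(t'/t)^b\,q_h(m,t)\le q_h(m,t')\le(t'/t_k)^b\,q_h(m,t_k).
\]
So all the limit values of $q_h(m,t')$ lie in $[\lambda,\lambda+t^bu_k'(m)]$. Letting $k\to\infty$ shows that $(m,t)$ is regular.

Now let $(m,t)$ be regular, write $\lambda:=\lambda(m,t)$, and fix $\ep>0$. Choose first $\varrho>0$ and then $\tau\in(0,t)$ so small that $\tau\le\ep\varrho^{1+a}$ and
\[
|q_h(m,t-\tau)-\lambda|\le\ep\qquad\text{for }0<|h|\le2\varrho .
\]
Set $L:=\tau^{1/a}N$, $R:=\lfloor\varrho N\rfloor$ and $t_N:=N^a(t-\tau)$. The functions $Q^N(\cdot,t-\tau)$ are monotone and converge on every finite grid. Hence, uniformly for $|j|\le R$,
\[
\Big|\frac{y_{i_N+j}(t_N)}N-Q(m,t-\tau)-\lambda\frac jN\Big|\le\ep\frac{|j|}N+o(1).
\]
Together with \eqref{macro}, this shows that
\begin{equation}\label{restart}
\F^\lambda_{i_N,R}(X^N(t_N);L)\le2\ep,\qquad NL^aR^{-1-a}\le2\ep
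\end{equation}
with probability tending to one.

By a diagonal argument, the same holds with $\ep=\ep_N\to0$ and corresponding $\varrho_N,\tau_N$, where $\ep_N$ decreases so slowly that $L\ge N^{1/2}$. Theorem \ref{thm:dyson} holds for every sequence of initial data satisfying \eqref{restart}, so its conclusion is uniform over such data. Since $t_N+L^a=N^at$, the Markov property at time $t_N$ completes the proof.
\end{proof}

\end{document}
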